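\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.5cm]{geometry}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem*{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{rem}{Remark}[section]

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fu}{\mathfrak u}

\title{A trace Paley-Wiener theorem for $p$-adic Galois symmetric spaces}
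\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

The trace Paley--Wiener theorem of Bernstein, Deligne and Kazhdan \cite{BDK} describes the functions on the dual of a $p$-adic group that are obtained by evaluating characters at a test function. In the relative Langlands program \cite{SV} one asks the same question for relative characters. These have functional equations and poles, and the poles are expected to be governed by $L$-factors.

We consider relative Bessel characters, which pair an invariant linear form with a Whittaker functional and make up the spectral side of relative Kuznetsov formulas. In the group case the answer is the generic Bernstein center \cite{BH,BP2}. Hermitian matrices are treated through the Jacquet--Ye comparison in \cite{FLO,BP2}. Coutens \cite{Cou} recently proved the theorem for $\GL_n(F)\backslash\GL_n(E)$, using Rankin--Selberg integrals, Kirillov models and the local Langlands correspondence. None of these tools is available for a general group. In this paper we prove a trace Paley--Wiener theorem for every Galois symmetric space of a group that has Whittaker data, including the exceptional groups, in every residual characteristic and with no multiplicity one hypothesis.

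Let $E/F$ be a quadratic extension of $p$-adic fields, and let $\mathbf H$ be a connected reductive $F$-group that is quasi-split over $E$. Put $H=\mathbf H(F)$ and $G=\mathbf H(E)$, and let $c$ be the Galois involution of $G$. The space
\[
X=\{x\in G\mid x^c=x^{-1}\}
\]
is the union of $H\backslash G$ and finitely many other open orbits. Relative Bessel characters factor through the Whittaker coinvariants $\cW(X)$ of $C_c^\infty(X)$. Let $Y$ be the variety of generic cuspidal data of $X$. Its points are pairs $y=(P,\sigma)$, where $P=LU$ is a parabolic subgroup and $\sigma$ is a generic, relatively cuspidal representation of $L$. The Weyl groupoid $W_X$ acts on $Y$, and we put $\Omega_\gen(X)=Y/W_X$. An open period followed by the Jacquet integral defines a relative character $I(y,f)$. As a function of $y$, it is a rational section of a vector bundle $\cV$ of multiplicity spaces. Let $r_P$ be the adjoint representation of ${}^LL$ on the Lie algebra of the dual unipotent radical. Our main result (Theorems~\ref{mainT} and~\ref{structure}) is the following.

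\begin{thm}
The map $f\mapsto I(\cdot,f)$ induces an isomorphism from $\cW(X)$ onto the space of rational sections $\Phi$ of $\cV$ that are supported on finitely many components, satisfy the functional equations under $W_X$, and are such that
\[
(P,\sigma)\longmapsto \frac{\Phi(P,\sigma)}{L(0,\sigma,r_P^\vee)}
\]
is regular. This space consists of the invariant sections of a $W_X$-equivariant vector bundle on $Y$. In particular, $\cW(X)$ is a maximal Cohen--Macaulay module over each component of $\Omega_\gen(X)$.
\end{thm}

Our starting point is the matrix Paley--Wiener theorem of Delorme, Harinck and Sakellaridis \cite{DHS}. There the Fourier image is described as a module generated by scattering operators, and the poles of these operators are not determined. Poles have two sources: the open periods, and the inverses of intertwining operators. We show that on a Galois symmetric space the first kind lies on walls. After passing to Whittaker coinvariants, the second kind avoids the closed dominant chamber. Since every point is conjugate to a dominant one, the generated module can then be computed exactly. The Galois hypothesis is needed, since the statement fails for the split torus of $\mathrm{PGL}_2$ (Remark~\ref{sharp}).

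We give two applications in which the Paley--Wiener space is identified, through base change, with a part of the Bernstein center of another group. The first covers the principal series of every split group with simply connected derived group (Theorem~\ref{splitT}). The second covers the whole generic spectrum when $\mathbf H$ is an inner form of $\GL_n$ (Theorem~\ref{innerT}). It recovers the isomorphism of \cite{Cou}, up to the normalization of the characters, and extends it to the quaternionic case. We do not identify $\Omega_\gen(X)$ with a space of Langlands parameters in general; this would require the supercuspidal case of Prasad's conjecture \cite{Pra}. Nor do we address the geometric transfer conjectured in \cite{Cou}.

Section~2 fixes notation, and Section~3 states the results that we quote. Section~4 studies cuspidal supports and locates the poles of open periods. Section~5 contains the main theorem, and Section~6 the applications.

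\section{Notation}

\begin{itemize}
\item $F$ is a finite extension of $\mathbb Q_p$. We write $\bar z$, $\Nm z$ and $\tr z$ for the conjugate, norm and trace of $z\in E$, and $\eta$ for the quadratic character of $E/F$. We fix a non-trivial character $\psi_F$ of $F$.
\item $G$ is viewed as an $F$-group by restriction of scalars. For an algebraic subgroup $Q$, we put $\delta_Q=|\det \mathrm{Ad}_Q|_F$.
\item For a parabolic subgroup $P=LU$, we write $P^-=LU^-$ for the opposite one, $i_P$ for normalized induction, $A_L$ for the split center of $L$, and $\fa_L^*=X^*(A_L)\otimes\mathbb R$. The torus of unramified characters of $L$ is $\mathcal X(L)$.
\item For an irreducible representation $\sigma$ of $L$, the absolute value of its central character defines $\Re\sigma\in\fa_L^*$. The sign is such that $\varrho_P=\Re\delta_P^{1/2}$ is the half sum of the roots in $U$. We call $\nu\in\fa_L^*$ \emph{dominant} if $\langle\nu,\alpha^\vee\rangle\ge0$ for all roots $\alpha$ in $U$.
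\item We fix a Borel subgroup $B=TN$ of $G$ and a generic character $\psi$ of $N^-$.
\item $\cS(Z)=C_c^\infty(Z)$. We write $\Omega(G)$ for the variety of cuspidal supports and $\mathfrak Z(G)$ for the Bernstein center. A function or section has \emph{finite support} if it is supported on finitely many connected components. For a quasi-split group $G'$, $\mathfrak Z_\gen(G')$ is the algebra of regular functions with finite support on the variety $\Omega_\gen(G')$ of generic cuspidal supports.
\end{itemize}

\section{Preliminaries}

\subsection{Galois symmetric spaces}

The group $G$ acts on $X$ by $x\cdot g=(g^c)^{-1}xg$. The stabilizer of $x$ is the fixed group of the Galois involution $\theta_x(g)=x^{-1}g^cx$. For a subgroup $Q$, we write $Q_x$ for the stabilizer of $x$ in $Q$. For a standard parabolic subgroup $P=LU$, put
\[
X_L=\{x\in X\mid \theta_x(P)=P^-\},\qquad X_P^\circ=X_L\cdot U,
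\]
and let $\mathcal P_X$ be the set of $P$ with $X_L\neq\emptyset$.

Let $P\in\mathcal P_X$. Then $X_P^\circ\cong X_L\times U$ is the open set where $\theta_x(P)$ is opposite to $P$. For $x\in X_L$ we have $X_L=x\{l\in L\mid\theta_x(l)=l^{-1}\}$, so $X_L$ is a Galois symmetric space for $L$. The action of $\theta_x$ on $\fa_L^*$ does not depend on $x\in X_L$. Its $(-1)$-eigenspace $\fa_{P,X}^*$ contains $\varrho_P$. Let $\cT_P\subset\mathcal X(L)$ be the corresponding subtorus.

Fix a positive function $\Delta_P$ on $X_L$ with $\Delta_P(x\cdot l)=\Delta_P(x)\delta_P(l)^{1/2}$. For $f\in\cS(X_P^\circ)$, define $f^P\in\cS(X_L)$ by
\[
f^P(x)=\Delta_P(x)\int_Uf(x\cdot u)\,du .
\]

The set $\mathcal P_X$ corresponds to the subsets of a basis of the restricted root system of $X$. Let $W_X(Q,P)$ be the set of elements of the little Weyl group that carry the subset of $P$ to that of $Q$. These sets form a groupoid $W_X$. We use two standard facts on root systems:
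\begin{enumerate}
\item[(W1)] $W_X(P,P)$ acts faithfully on $\fa_{P,X}^*$.
\item[(W2)] For every $\nu\in\fa_{P,X}^*$ there are $Q$ and $w\in W_X(Q,P)$ such that $w\nu$ is dominant.
\end{enumerate}

\subsection{Whittaker coinvariants and local coefficients}

Let $\Wh$ be the exact functor of $(N^-,\psi)$-coinvariants, and $\Wh_L$ its analogue for a standard Levi subgroup. For every smooth representation $V$ of $L$, the Jacquet integral over $U^-$ gives a natural map $\mathcal J:i_PV\to\Wh_L(V)$, which induces an isomorphism $\Wh(i_PV)\cong\Wh_L(V)$ \cite{CS}. Hence, for any parabolic subgroup, the spaces $\Wh(i_P(\sigma\chi))$ form a vector bundle on $\mathcal X(L)$. Its rank is at most one if $\sigma$ is irreducible.

Let $P_1,P_2$ be adjacent parabolic subgroups with Levi subgroup $M$, and let $\alpha$ be the reduced root of $A_M$ that lies in $P_2$ but not in $P_1$. Let $r_\alpha$ be the adjoint representation of ${}^LM$ attached to $\alpha$. The following is contained in \cite[Theorem 3.5 and \S7]{Sha} and \cite[IV.1]{Wal}.

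\begin{theo}[Shahidi, Harish-Chandra]\label{shahidi}
Let $\tau$ vary in an $\mathcal X(M)$-orbit of supercuspidal representations with $\Wh(i_{P_1}\tau)\ne0$. Up to an invertible regular function, the standard intertwining operator $i_{P_1}\tau\to i_{P_2}\tau$ acts on the Whittaker line bundles by
\[
L(0,\tau,r_\alpha^\vee)/L(1,\tau,r_\alpha).
\]
Both $L$-factors are inverses of regular functions. The operator and $L(0,\tau,r_\alpha^\vee)$ can have poles only where $\langle\Re\tau,\alpha^\vee\rangle=0$. The factor $L(1,\tau,r_\alpha)$ can have poles only where $\langle\Re\tau,\alpha^\vee\rangle<0$.
\end{theo}

We recall a consequence, due to Casselman and Shahidi \cite{CSh}.

\begin{lem}\label{dominant}
An irreducible generic representation $\pi$ embeds in some $i_{P_1}\tau$ with $\tau$ supercuspidal and $\Re\tau$ dominant.
\end{lem}

\begin{proof}
Start with any embedding in $i_{P_1}\tau$. If $\Re\tau$ is not dominant, there is an adjacent $P_2$ as above with $\langle\Re\tau,\alpha^\vee\rangle>0$. The intertwining operator is regular at $\tau$ and non-zero on Whittaker coinvariants, so it is injective on $\pi$. This step lowers the number of roots on which $\Re\tau$ is negative.
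\end{proof}

\subsection{The matrix Paley--Wiener theorem}

Let $P=LU\in\mathcal P_X$ and let $\sigma$ be an irreducible representation of $L$. An $L$-map $\ell:\cS(X_L)\to\sigma$ is \emph{cuspidal} if the smooth functions on $X_L$ representing the forms $\langle\ell(\cdot),v^\vee\rangle$, $v^\vee\in\sigma^\vee$, have compact support modulo $A_L$. These maps form a finite-dimensional space $\mathcal M_y$, where $y=(P,\sigma)$. Let $\widetilde Y$ be the set of $y$ with $\mathcal M_y\ne0$. It is a disjoint union of $\cT_P$-orbits, hence of smooth affine varieties, and $W_X$ acts on it by conjugation. We write $\Re y=\Re\sigma\in\fa_{P,X}^*$ and call $y$ \emph{unitary} if $\Re y=0$.

The quotients $\cC_y=\Hom(\mathcal M_y,\sigma)$ of $\cS(X_L)$ form an algebraic family of representations. The \emph{open period} is a rational family of $G$-maps
\[
R_y:\cS(X)\longrightarrow i_P\cC_y
\]
such that, for $f\in\cS(X_P^\circ)$, the vector $R_yf(1)$ is the image of $f^P$. On each component it has a denominator independent of $f$. It was constructed in \cite{BD} and is the Radon transform of \cite{DHS}; see \cite{MOY,CM} for more general intertwining periods. Let $\mathsf M_y:i_{P^-}\cC_y\to i_P\cC_y$ be the standard intertwining operator. Let $\mathcal A$ be the smooth $G$-module of regular sections with finite support of $y\mapsto i_{P^-}\cC_y$.

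The next statement holds for all symmetric spaces. It collects the results of \cite{DHS} on normalized constant terms, scattering operators and the Schwartz space, which are summarized in the introduction there.

\begin{theo}[Delorme--Harinck--Sakellaridis]\label{DHS}
For $w\in W_X(Q,P)$ there are rational families of $G$-isomorphisms $S_w(y):i_{P^-}\cC_y\to i_{Q^-}\cC_{wy}$. They define an action of $W_X$ on rational sections, and they are regular at unitary points. The map
\[
f\longmapsto\big(y\mapsto \mathsf M_y^{-1}R_yf\big)
\]
is an isomorphism from $\cS(X)$ onto the $W_X$-invariants of $\mathcal A^+=\sum_wS_w\mathcal A$.
\end{theo}

Let $Y\subset\widetilde Y$ be the union of the components on which $\sigma$ is generic. It is $W_X$-stable, because the $S_w$ are generically isomorphisms. We write $Y^0$ for its unitary points and $Y^+$ for the points with $\Re y$ dominant.

\section{Cuspidal support and poles of open periods}

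The following lemma is the only place where the Galois structure is used. It combines the geometric lemma for symmetric spaces \cite{Off2} with an identity of modular characters due to Lapid and Rogawski \cite{LR}. We include the proof.

\begin{lem}\label{geom}
Let $P_1=MU_1$ be a parabolic subgroup, $\tau$ an irreducible supercuspidal representation of $M$, and $Z\subset X$ a closed $P_1$-stable subset. Suppose that $\Hom_{P_1}(\cS(Z),\delta_{P_1}^{1/2}\tau)\neq0$. Then there is $x\in Z$ with $\theta_x(M)=M$ and $\Hom_{M_x}(\tau^\vee,\mathbb C)\ne0$. In particular, the central character of $\tau$ is trivial on $A_M^{\theta_x}$.
\end{lem}

\begin{proof}
The group $P_1$ has finitely many orbits on $X$ \cite{HW}, so the hypothesis also holds for one orbit $x\cdot P_1\subset Z$. By \cite[Lemma 2.4]{HW}, $P_1$ contains a $\theta_x$-stable maximal split torus. Moving $x$ in its orbit, we may assume that this torus lies in $M$. Write $\theta=\theta_x$. Frobenius reciprocity gives a non-zero element
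\[
\xi\in\Hom_{P_{1,x}}\big(\tau^\vee,\delta_{P_{1,x}}\delta_{P_1}^{-1/2}\big).
\]
The group $V=M\cap\theta(U_1)$ is the unipotent radical of the parabolic subgroup $M\cap\theta(P_1)$ of $M$. For $v\in\mathrm{Lie}\,V$, the unipotent element $\exp(v+\theta v)\in P_{1,x}$ projects to $\exp v\in M$. Thus $\xi$ is $V$-invariant. As $\tau$ is supercuspidal, $V=1$, and so $\theta(M)=M$.

It remains to see that $\delta_{P_1}=\delta_{P_{1,x}}^2$ on $M_x$. Write $\fu_1=\fu'\oplus\fu''$, with $\fu'=\fu_1\cap\theta\fu_1$ and $\fu''=\fu_1\cap\theta\fu_1^-$. The involution $\theta$ identifies the $M_x$-module $\fu''$ with its dual $\fu_1^-\cap\theta\fu_1$, so $\fu''$ contributes trivially to $\delta_{P_1}$. Since $\theta$ is semilinear on the $E$-vector space $\fu'$, we have $\fu'=(\fu')^\theta\otimes_FE$. Finally $\mathrm{Lie}\,P_{1,x}=\mathfrak m^\theta\oplus(\fu')^\theta$, which gives the identity.
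\end{proof}

A relatively cuspidal representation need not be supercuspidal, but we can control its cuspidal support. The last step of the next proof is the usual support argument of Jacquet and Casselman, in the relative form of \cite{KT}.

\begin{prop}\label{unitary}
If $(P,\sigma)\in Y^0$, then the cuspidal support of $\sigma$ is unitary.
\end{prop}

\begin{proof}
Replacing $X$ by the Levi variety of $P$, we may assume $P=G$. Let $\ell:\cS(X)\to\sigma$ be non-zero and cuspidal. Embed $\sigma$ in $i_{P_1}\tau$ as in Lemma~\ref{dominant}, with $P_1$ standard, and suppose that $\nu=\Re\tau\ne0$. Since $\Re\sigma=0$, the dominant vector $\nu$ defines a proper parabolic subgroup $Q=LU\supset P_1$.

Consider the non-zero $P_1$-map $\lambda(f)=\ell(f)(1)$. Every $x$ as in Lemma~\ref{geom} satisfies $\theta_x\nu=-\nu$, hence $\theta_x(Q)=Q^-$. Applying that lemma to $Z=X\setminus X_Q^\circ$, we see that $\lambda$ is non-zero on $\cS(X_Q^\circ)$. On this space $\lambda(f)=\lambda'(f^Q)$, where $\lambda'$ is a non-zero map on $\cS(X_L)$ that transforms by a character under $A_L$.

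Choose $x\in X_L$ and a compact open subgroup $K=K_{U^-}K_LK_U$ with $\lambda'(\mathbf 1_{x\cdot K_L})\ne0$. Then $\lambda'(\mathbf 1_{x\cdot aK_L})\ne0$ for all $a\in A_L$. Take $a$ with $\theta_x(a)=a^{-1}$ and $|\alpha(a)|>1$ for all roots $\alpha$ in $U$. The set $x\cdot K_LK_U$ is open. For large $n$ it therefore contains $x\cdot a^nK_{U^-}a^{-n}$, and moreover $a^{-n}K_Ua^n\subset K_U$. Hence
\[
x\cdot a^nK=x\cdot a^nK_LK_U,\qquad\text{and so}\qquad \ell(\mathbf 1_{x\cdot a^nK})\ne0 .
\]
But $x\cdot a^n=xa^{2n}$ leaves every subset that is compact modulo $A_G$, and $(\sigma^\vee)^K$ is finite-dimensional. This contradicts the cuspidality of $\ell$.
\end{proof}

\begin{prop}\label{poles}
Let $(P,\sigma)\in Y^0$.
\begin{enumerate}
\item There is a finite union $\Sigma\subset\cT_P$ of unitary translates of subtori of codimension one with the following property. If $\chi\notin\Sigma$ and a $G$-map $A:\cS(X)\to i_P(\sigma\chi)$ satisfies $Af(1)=0$ for all $f\in\cS(X_P^\circ)$, then $A=0$.
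\item Every irreducible polar divisor of $R$ on $Y$ meets $Y^0$.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition~\ref{unitary}, there are $P_1=MU_1\subset P$ and a unitary supercuspidal $\tau$ with $\sigma\subset i_{P_1\cap L}^L\tau$. A non-zero $A$ as in (1) gives a non-zero $P_1$-map $\cS(X\setminus X_P^\circ)\to\delta_{P_1}^{1/2}\tau\chi$. By Lemma~\ref{geom}, there is $x\notin X_P^\circ$ with $\theta_x(M)=M$ and
\[
\chi(a)=\omega_\tau(a)^{-1}\qquad\text{for all }a\in A_M^{\theta_x},
\]
where $\omega_\tau$ is the central character. Since $\theta_x(P)\ne P^-$, we have $\theta_x\varrho_P\ne-\varrho_P$. So there is $a\in A_M^{\theta_x}$ with $\delta_P(a)\neq1$. As $\delta_P\in\cT_P$, the character $\chi\mapsto\chi(a)$ of $\cT_P$ is non-trivial. Its fiber above $\omega_\tau(a)^{-1}$, a number of absolute value one, is a finite union of unitary translates of a subtorus of codimension one. Only finitely many involutions $\theta_x|_{A_M}$ occur, and this proves (1).

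Let $Z=\{h=0\}\subset\cT_P$ be an irreducible divisor along which $\chi\mapsto R_{(P,\sigma\chi)}$ has a pole of order $m>0$. At a general point of $Z$, the map $h^mR$ is defined and non-zero. For $f\in\cS(X_P^\circ)$ the function $Rf(1)$ is regular, so $h^mRf(1)$ vanishes on $Z$. Since $\cC_y$ is a multiple of $\sigma\chi$, part (1) shows that $Z$ is a component of $\Sigma$. This proves (2).
\end{proof}

Part (1) also shows that the property used above to describe $R_y$ characterizes it.

\section{A trace Paley-Wiener theorem}

\subsection{Relative characters}

Put $\cW(X)=\Wh(\cS(X))$. Its dual is the space of $(N^-,\psi)$-equivariant distributions on $X$. Consider the vector bundles on $Y$
\[
\cV_y=\Wh_L(\cC_y)\cong\Wh(i_P\cC_y),\qquad \cN_y=\Wh(i_{P^-}\cC_y),
\]
both of rank $\dim\mathcal M_y$.

\begin{definition}[Relative character]
For $f\in\cS(X)$, let $I(\cdot,f)$ be the rational section of $\cV$ given by
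\[
I(y,f)=\mathcal J(R_yf).
\]
\end{definition}

Pairing $I(y,f)$ with $\ell\in\mathcal M_y$ and a Whittaker functional of $\sigma$ gives the usual scalar relative Bessel character of $i_P\sigma$. The operator $\mathsf M_{wy}S_w(y)\mathsf M_y^{-1}$ induces a rational isomorphism $B_w(y):\cV_y\to\cV_{wy}$, and Theorem~\ref{DHS} gives $I(wy,f)=B_w(y)I(y,f)$.

Let $y=(P,\sigma)\in Y$, and let $(M,\tau)$ be the cuspidal support of $\sigma$. By Proposition~\ref{unitary}, $\Re\tau=\Re\sigma$. The Langlands--Shahidi factors of $\sigma$ are therefore
\[
L_0(y)=L(0,\sigma,r_P^\vee)=\prod_\alpha L(0,\tau,r_\alpha^\vee),\qquad
L_1(y)=L(1,\sigma,r_P)=\prod_\alpha L(1,\tau,r_\alpha),
\]
where $\alpha$ runs over the reduced roots of $A_M$ in $U$. The reader may take these products as the definition. Let $\mathsf m=\Wh(\mathsf M)$, a rational isomorphism from $\cN$ to $\cV$.

\begin{lem}\label{factors}
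The functions $L_0^{-1}$ and $L_1^{-1}$ are regular and vanish identically on no component. The function $L_1^{-1}$ has no zero on $Y^+$. As sheaves of rational sections,
\[
\mathsf m(L_1\cN)=L_0\cV .
\]
\end{lem}

\begin{proof}
The first two assertions follow from Theorem~\ref{shahidi}, because $\Re\tau=\Re y$ and $\varrho_P\in\fa_{P,X}^*$ is strictly dominant. An embedding of $\sigma$ in a representation of $L$ induced from $\tau$ is an isomorphism on Whittaker coinvariants. The operator $i_{P^-}\sigma\to i_P\sigma$ is the restriction of a product of operators between adjacent parabolic subgroups, one for each $\alpha$. By Theorem~\ref{shahidi}, $\mathsf m$ is thus $L_0/L_1$ times an isomorphism of vector bundles.
\end{proof}

\subsection{The theorem}

Let $PW(X)$ be the space of rational sections $\Phi$ of $\cV$ such that
\begin{enumerate}
\item $\Phi$ has finite support;
\item $\Phi(wy)=B_w(y)\Phi(y)$ for all $w\in W_X$;
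\item $L_0^{-1}\Phi$ is regular on $Y$.
\end{enumerate}

\begin{theo}\label{mainT}
The map $f\mapsto I(\cdot,f)$ induces an isomorphism of $\mathfrak Z(G)$-modules
\[
\cW(X)\cong PW(X).
\]
\end{theo}

\begin{proof}
Let $\cN^+=\sum_wS_w\cN$. This is a coherent, $W_X$-equivariant sheaf of rational sections of $\cN$. It equals $\cN$ in a Zariski neighborhood of $Y^0$, because the $S_w$ are regular there. The functor $\Wh$ is exact, and it commutes with localization and with averaging over $W_X$. By Theorem~\ref{DHS}, the map $f\mapsto\mathsf m^{-1}I(\cdot,f)$ therefore gives an isomorphism
\begin{equation}\label{iso}
\cW(X)\cong\Gamma(Y,\cN^+)^{W_X},
\end{equation}
where $\Gamma$ denotes sections with finite support. In particular our map is injective, and its image satisfies conditions 1 and 2.

We prove condition 3. By Lemma~\ref{factors}, $L_0^{-1}I(\cdot,f)$ is a section of $\mathsf m(L_0^{-1}\cN^+)$, and near $Y^0$ this sheaf equals $L_1^{-1}\cV\subset\cV$. So $L_0^{-1}I(\cdot,f)$ is regular at every point of $Y^0$. On a smooth variety, the locus where a rational section of a vector bundle is not regular is a union of divisors. Since $L_0^{-1}$ and $\mathcal J$ are regular, each of these divisors is a polar divisor of $R$, so it meets $Y^0$ by Proposition~\ref{poles}. Hence there are none.

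Conversely, let $\Phi\in PW(X)$ and $\Psi=\mathsf m^{-1}\Phi$. By Lemma~\ref{factors}, $\Psi$ is an invariant section of $L_1\cN$, so it is regular at every point of $Y^+$. Let $y\in Y$. By (W2) we can write $y=wy'$ with $y'\in Y^+$. The germ of $\Psi$ at $y$ is the image under $S_w$ of its germ at $y'$, so it belongs to the stalk of $S_w\cN\subset\cN^+$. As this holds at every $y$, the section $\Psi$ belongs to the right side of \eqref{iso}.
\end{proof}

\begin{rem}
The decomposition of $X$ into $G$-orbits decomposes each $X_L$, and hence $\cV$. The relative characters of functions on $H\backslash G$ are exactly the elements of $PW(X)$ with values in the summand attached to this orbit. The same holds for $f\in C_c^\infty(G)$, since this space surjects onto $\cS(H\backslash G)$.
\end{rem}

\begin{rem}\label{sharp}
Let $X$ be instead the quotient of $\mathrm{PGL}_2(F)$ by a split torus. It is the space of binary quadratic forms of discriminant $1$. If $p(x)$ is the first coefficient of $x$, the open period is $\int f(x)\chi(p(x))^{-1}|p(x)|^{-1/2}dx$. It has a pole at $\chi=|\cdot|^{1/2}$. The image of the residue contains the Steinberg representation, so the relative character also has a pole there, although $L(0,\chi^{-2})$ is finite. Thus Theorem~\ref{mainT} fails for this space.
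\end{rem}

\subsection{Structure over the Bernstein center}

A component of $\Omega_\gen(X)=Y/W_X$ has the form $Y'/W'$, where $Y'$ is a component of $Y$ and $W'$ is its stabilizer. By (W1), $W'$ acts faithfully on $Y'$.

\begin{theo}\label{structure}
\begin{enumerate}
\item We have $\cN\subset\cN^+\subset L_1\cN$. The sheaf $\cN^+$ equals $\cN$ at every point of $Y^+$, and it is a vector bundle on $Y$.
\item Over each component of $\Omega_\gen(X)$, the module $\cW(X)$ is maximal Cohen--Macaulay of rank $\dim\mathcal M_y$. In particular it is reflexive, and it is locally free at smooth points.
\item For $y$ in general position, the vectors $I(y,f)$ span $\cV_y$.
\end{enumerate}
\end{theo}

\begin{proof}
Suppose that $y\in Y'$ has trivial stabilizer. Choose a regular function $h$ on $Y'$ equal to $1$ at $y$ and to $0$ at the other points of $W'y$. For a section $n$ of $\cN^+$ on $Y'$, the invariant section $\sum_wS_w(hn)$ has the same image as $n$ in the fiber of $\cN^+$ at $y$. By Nakayama's lemma, invariant sections generate $\cN^+$ at $y$. This gives (3). By Theorem~\ref{mainT}, it also gives $\cN^+\subset L_1\cN$ at $y$.

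Since $L_1\cN$ is locally free, it is enough to prove this inclusion at one point of each irreducible divisor $Z$. The only remaining case is that of a divisor fixed pointwise by some $w\ne1$. Then $Z$ is a connected component of the fixed locus of $w$. For $y\in Z$, the vector $\Re y$ is fixed by $w$, so twisting $y$ by $-t\Re y$ for $0\le t\le1$ stays in $Z$. Thus $Z$ meets $Y^0$, where $\cN^+=\cN$. This proves the inclusions.

By Lemma~\ref{factors}, $\cN^+=\cN$ at the points of $Y^+$. By equivariance and (W2), $\cN^+$ is locally free everywhere. Finally, $\Gamma(Y',\cN^+)$ is a maximal Cohen--Macaulay module over $\mathbb C[Y']^{W'}$, and its $W'$-invariants are a direct summand. So (2) follows from \eqref{iso}.
\end{proof}

Let $b:\Omega_\gen(X)\to\Omega(G)$ send $(P,\sigma)$ to the cuspidal support of $i_P\sigma$. It is finite on each component, and $\mathfrak Z(G)$ acts on $\cW(X)$ through $b$. Let $\deg_yb$ be the length of the scheme-theoretic fiber of $b$ at the class of $y$.

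\begin{coro}\label{mult}
Let $z\in\Omega(G)$, and let $\mathcal B_z$ be the space of $(N^-,\psi)$-equivariant distributions on $X$ that vanish on $\mathfrak m_z\cS(X)$, where $\mathfrak m_z$ is the maximal ideal of $z$. Then $\mathcal B_z\ne0$ if and only if $z$ is in the image of $b$. If the points above $z$ are smooth, then
\[
\dim\mathcal B_z=\sum_{y\in b^{-1}(z)}\deg_yb\cdot\dim\mathcal M_y .
\]
For every irreducible generic $\pi$ with cuspidal support $z$, the space $\Hom_G(\cS(X),\pi)$ embeds in $\mathcal B_z$.
\end{coro}

\begin{proof}
The space $\mathcal B_z$ is dual to $\cW(X)/\mathfrak m_z\cW(X)$, so the first two assertions follow from Theorem~\ref{structure}. The embedding is composition with a Whittaker functional of $\pi$.
\end{proof}

\section{Application to base-change}

\subsection{Principal series of split groups}

Let $\mathbf G'$ be a split $F$-group with simply connected derived group, with a pinning $(\mathbf B',\mathbf T',x_\alpha)$ and Weyl group $W$. Let $\iota$ be the involution that inverts $\mathbf T'$ and exchanges $x_\alpha(t)$ and $x_{-\alpha}(t)$ for simple $\alpha$. Let $\mathbf H$ be the form of $\mathbf G'$ defined by $g^c=\iota(\bar g)$ on $G=\mathbf G'(E)$. We take $B=\mathbf B'(E)$ and $\psi(x_{-\alpha}(u))=\psi_F(\tr u)$. Every standard $P$ lies in $\mathcal P_X$, and $X_L=X\cap L$. We let $\Delta_P$ be the restriction of $\delta_P^{1/4}$ to $X_L$.

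In particular $X_T$ is $T'=\mathbf T'(F)$, on which $T$ acts through the norm. Let $\widehat T'$ be the variety of characters of $T'$. The forms $\varphi\mapsto\int_{T'}\varphi\xi^{-1}$, for $\xi\in\widehat T'$ with $\xi\circ\Nm=\sigma$, are a basis of $\mathcal M_{(B,\sigma)}$. So, over the part of $Y$ where $P=B$, sections of $\cV$ are functions on $\widehat T'$. We write $R_\xi$ and $I(\xi,f)$ for the corresponding coordinates, $\xi_\alpha=\xi\circ\alpha^\vee$, and $\gamma(\omega)=\gamma(0,\omega,\psi_F)$ for Tate's factor.

For $\GL_n$, functional equations of the following kind appear in \cite{Off1,FLO}.

\begin{lem}\label{rankone}
Let $\alpha$ be simple and $\xi'=s_\alpha\xi\cdot(\eta\circ\alpha)$. Then
\[
\gamma(\xi_\alpha^{-1})\,I(\xi,f)=\gamma(\xi_\alpha)\,I(\xi',f).
\]
\end{lem}

\begin{proof}
\emph{The case of $\GL_2$.} Multiplication by $\mathrm{diag}(1,-1)$ identifies $X$ with the invertible Hermitian matrices $h=\left(\begin{smallmatrix}p&v\\ \bar v&r\end{smallmatrix}\right)$, with action ${}^t\bar ghg$. Put $d=-\det h$, $\xi=(\xi_1,\xi_2)$ and $\omega=\xi_1/\xi_2$, so that $\xi'=(\xi_2\eta,\xi_1\eta)$. With $dh$ an invariant measure, and by analytic continuation,
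\[
R_\xi f(x_{-\alpha}(u))=\int_X f(h)\,\xi_2(d)^{-1}|d|^{1/2}\,\omega(p_u)^{-1}|p_u|^{-1}dh,
\qquad p_u=r\,\Nm\Big(u-\frac{\bar v}r\Big)-\frac dr .
\]
Assume first that $f$ is supported in $\{r\ne0\}$ and that $\Re\omega>0$. The map $h\mapsto p_u$ is a submersion. By Tate's functional equation, multiplying by $\gamma(\omega^{-1})$ replaces $\omega(p_u)^{-1}|p_u|^{-1}$ by $\int\omega(t)\psi_F(tp_u)\,dt$. The integral in $t$ may be taken over a large ball independent of $u$.

As a ball $\mathcal O\subset E$ around $0$ grows, the Gauss integral $\int_{\mathcal O}\psi_F(s\Nm u-\tr u)\,du$ stays $O(|s|^{-1})$ and tends to $\kappa\,\eta(s)|s|^{-1}\psi_F(-1/s)$, for a constant $\kappa$. We apply this with $s=tr$ and use dominated convergence. On $\{r\neq0\}$, the distribution $\gamma(\omega^{-1})I(\xi,\cdot)$ is then given by the function
\[
\kappa\,\frac{\eta(r)|d|^{1/2}}{|r|}\,\psi_F\Big(-\frac{\tr v}r\Big)\,\xi_2(d)^{-1}\int_{F^\times}(\omega\eta)(t)\,\psi_F\Big(-\frac{td+t^{-1}}r\Big)\,d^\times t .
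\]
The last integral stabilizes, locally uniformly in $h$, so the formula extends to all $\xi$. The substitution $t\mapsto1/(td)$ turns it into the same formula for $\xi'$.

Let $\Lambda$ be the difference of the two sides of the lemma. For general $\xi$, the map $f\mapsto(g\mapsto\Lambda(gf))$ takes values in the Whittaker model of the irreducible representation $i_B(\xi\circ\Nm)\cong i_B(\xi'\circ\Nm)$. The set $\{r\ne0\}$ is $B^-$-stable. So a function supported in it is sent to a Whittaker function that vanishes on $B^-$, and this is zero by the theory of the Kirillov model. The translates of $\{r\neq0\}$ cover $X$, so $\Lambda=0$.

\emph{The case of $\SL_2$.} Here $X=\{d=1\}$. Extend $f$ to Hermitian matrices by $f(th)=f(h)$ for $t$ in a small open subgroup of $F^\times$, and by zero elsewhere. This multiplies both sides by the same positive constant, so the previous case applies.

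\emph{The general case.} Let $P=LU$ be attached to $\alpha$. The corresponding Levi subgroup of $\mathbf G'$ is the product of $\GL_2$ or $\SL_2$ with a split torus, so the lemma holds for $X_L$. For general $\xi$, the representations of $L$ induced from $\xi\circ\Nm$ and $\xi'\circ\Nm$ are irreducible, and the Jacquet integrals identify both with one Whittaker model $\pi$. Put
\[
A=\gamma(\xi_\alpha^{-1})R_\xi-\gamma(\xi_\alpha)R_{\xi'}:\cS(X)\longrightarrow i_P\pi\cong i_B(\xi\circ\Nm).
\]
For $f\in\cS(X_P^\circ)$, the vector $R_\xi f(1)\in\pi$ is the open period of $f^P$ on $X_L$. Indeed, this follows from Proposition~\ref{poles}(1) for $X_L$. The same holds for $\xi'$, so $Af(1)=0$ for such $f$. As $X_B^\circ\subset X_P^\circ$, Proposition~\ref{poles}(1) gives $A=0$ for general $\xi$. We conclude by applying the Jacquet integral over $U^-$.
\end{proof}

Choose $\lambda_0\in X^*(\mathbf T')$ with $\langle\lambda_0,\alpha^\vee\rangle=1$ for all simple $\alpha$. For $\zeta\in\widehat T'$, put
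\[
I^\natural(\zeta,f)=\prod_{\alpha>0}\gamma(\zeta_\alpha^{-1}\eta)\cdot I\big(\zeta\cdot(\eta\circ\lambda_0),f\big).
\]
This is a relative character of $i_B(\zeta\circ\Nm)$, the base change of the principal series of $\mathbf G'(F)$ attached to $\zeta$.

\begin{theo}\label{splitT}
The functions $I^\natural(\cdot,f)$, $f\in\cS(X)$, are exactly the $W$-invariant regular functions with finite support on $\widehat T'$. In other words, they form the principal series part of $\mathfrak Z_\gen(\mathbf G'(F))$.
\end{theo}

\begin{proof}
A simple reflection $s_\alpha$ permutes the positive roots other than $\alpha$, and $\lambda_0-s_\alpha\lambda_0=\alpha$. So $I^\natural(\cdot,f)$ is $W$-invariant by Lemma~\ref{rankone}. For any section $\Phi$, define $\Phi^\natural$ by the same formula. Since $L_0=\prod_{\alpha>0}L(0,\zeta_\alpha^{-1})L(0,\zeta_\alpha^{-1}\eta)$, the section $L_0^{-1}\Phi$ is regular if and only if $D\Phi^\natural$ is regular, where
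\[
D(\zeta)=\prod_{\alpha>0}L(0,\zeta_\alpha^{-1})^{-1}L(1,\zeta_\alpha\eta)^{-1}.
\]
The zeros of $D$ are simple and lie on the divisors $\{\zeta_\alpha=1\}$ and $\{\zeta_\alpha=\eta|\cdot|^{-1}\}$, $\alpha>0$. The first is fixed pointwise by $s_\alpha$, so an invariant function has even order along it. The second is sent by $s_\alpha$ to $\{\zeta_\alpha=\eta|\cdot|\}$, and no component of this divisor is a zero of $D$. Hence Theorem~\ref{mainT} implies that $I^\natural(\cdot,f)$ is regular.

Conversely, let $\Phi^\natural$ be regular and invariant with finite support, and extend $\Phi$ by zero where $P\ne B$. By Theorem~\ref{structure}(3), the operators $B_w$ are determined by the sections $I(\cdot,f)$. The functional equations are therefore the identities $\Phi^\natural(w\zeta)=\Phi^\natural(\zeta)$. So $\Phi\in PW(X)$, and Theorem~\ref{mainT} applies.
\end{proof}

\subsection{Inner forms of $\GL_n$}

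Let $\mathbf H=\GL_{n/e}(\mathbb D)$, where $\mathbb D$ is $F$ (and $e=1$) or the quaternion division algebra (and $e=2$). Then $G=\GL_n(E)$, and $X$ is the single orbit
\[
X_n=\{x\in\GL_n(E)\mid\bar xx=\epsilon\},\qquad x\cdot g=\bar g^{-1}xg,
\]
where $\epsilon=1$ if $e=1$, and $\epsilon\in F^\times$ is not a norm if $e=2$. The space $X_m$ is empty unless $e\mid m$. Call an irreducible representation $\pi$ of $\GL_m(E)$ \emph{distinguished} if it is a quotient of $\cS(X_m)$, and write $\pi^*$ for its conjugate dual. Call $\rho_1\times\dots\times\rho_l$ \emph{regular} if the $\rho_j$ are distinguished, supercuspidal and pairwise non-isomorphic. We use the following known results.

\begin{itemize}
\item For irreducible $\pi$, $\dim\Hom(\cS(X_m),\pi)\le1$, and equality implies $\pi\cong\pi^*$ \cite{Fli,Con}.
\item For even $m$, a supercuspidal representation is distinguished for $e=2$ if and only if it is distinguished for $e=1$ \cite{BP1}.
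\item For $e=1$, base change is a bijection from the generic supercuspidal representations of the quasi-split group $U(m)$ onto the regular representations of $\GL_m(E)$ \cite{Moe,Mok,Mat}. Here a Whittaker datum is fixed and, as in \cite{Cou}, base change is stable for odd $m$ and unstable for even $m$.
\end{itemize}

\begin{theo}\label{innerT}
If $e=1$, base change identifies $\Omega_\gen(X)$ with $\Omega_\gen(U(n))$. If $e=2$, it identifies $\Omega_\gen(X)$ with the union of those components for which the base change $\rho_1\times\dots\times\rho_l$ of the factor on the unitary group has all $\rho_j$ of even degree. In both cases $\cW(X)$ is isomorphic, as a $\mathfrak Z(G)$-module, to the corresponding ideal of $\mathfrak Z_\gen(U(n))$.
\end{theo}

\begin{proof}
The elements of $\mathcal P_X$ have type $(n_1,\dots,n_k,n_0,n_k,\dots,n_1)$ with $n_0\ge0$, and $X_L\cong X_{n_0}\times\prod_i\GL_{n_i}(E)$. So a point of $Y$ is a tuple $(\tau_1,\dots,\tau_k,\sigma_0,\tau_k^*,\dots,\tau_1^*)$, where the $\tau_i$ are supercuspidal and $\sigma_0$ is generic and relatively cuspidal for $X_{n_0}$. The groupoid permutes the $\tau_i$ and exchanges $\tau_i$ with $\tau_i^*$. All the spaces $\mathcal M_y$ have dimension one.

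We show by induction on $n$ that the generic relatively cuspidal representations $\sigma$ of $G$ are the regular ones. Suppose that $(G,\sigma)\in Y$. By Proposition~\ref{unitary}, $\sigma$ is a product of unitary supercuspidal representations, and it is the only irreducible representation with its cuspidal support $z$. By Lemma~\ref{geom}, its factors consist of conjugate-dual pairs and of distinguished representations. Pairing off equal distinguished factors, we write $\sigma=\prod_{i=1}^k(\tau_i\times\tau_i^*)\times\sigma_0$ with $\sigma_0$ regular.

Suppose that $k>0$. By induction, $z$ is the image of a point of $Y$ with $P\ne G$. Let $\cS'$ be the summand of $\cS(X)$ attached to the proper parabolic subgroups in Theorem~\ref{DHS}. By Theorem~\ref{structure}, $\cS'/\mathfrak m_z\cS'\ne0$. Representations killed by $\mathfrak m_z$ are modules over a finite-dimensional algebra, so this one has an irreducible quotient, which must be $\sigma$. But $\sigma$ is also a quotient of the complementary summand, which contradicts multiplicity one. Thus $\sigma$ is regular.

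Conversely, a regular $\sigma$ is distinguished, by Frobenius reciprocity on the closed orbit of a block diagonal $x$, as in the proof of Lemma~\ref{geom}. By Corollary~\ref{mult}, its cuspidal support comes from a point of $Y$. No two of its factors are conjugate-dual to each other, so this point has $P=G$.

The description of $\Omega_\gen(X)$ now follows from the results quoted above. Each component is a product of varieties $(\mathbb C^\times)^a/S_a$ and $(\mathbb C^\times)^a/(S_a\ltimes\{\pm1\}^a)$. Its coordinate ring is therefore factorial, and a reflexive module of rank one over it is free. We conclude by Theorem~\ref{structure}.
\end{proof}

\end{document}
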